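\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathcal{E}}
\newcommand\LL{\mathcal{L}}
\newcommand\M{\mathcal{M}}
\renewcommand\S{\mathcal{S}}
\newcommand\dd{\,\mathrm{d}}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\begin{document}

\title[An exact uncertainty principle]{An exact uncertainty principle for pairs of weights and the rigidity of Hardy's theorem}
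\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a nonzero function $f \in L^2(\R^d)$ can satisfy
\[ |f(x)| \lesssim e^{-\omega(|x|)} \qquad \text{and} \qquad |\widehat f(\xi)| \lesssim e^{-\eta(|\xi|)} . \]
Here $\omega$ and $\eta$ are any two weight functions, convex in $\log t$, that grow at least like some positive power of $t$. The answer is an inequality for conjugate trigonometric polynomials. It is necessary and sufficient as it stands, with no change of scale and no polynomial factor. It yields a formula for the uncertainty threshold of every pair of weight functions and decides what happens at the threshold. We also show that Hardy's theorem is the only rigid statement of its kind: the solutions are either dense in $L^2(\R^d)$ or form a finite-dimensional space of polynomial multiples of one Gaussian. For regularly varying weights we find that existence at the threshold depends on the sign of a second-order term.
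\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Intro}

\subsection{An exact condition for simultaneous decay}

A nonzero function and its Fourier transform
\[ \widehat f(\xi) = \int_{\R^d} f(x) e^{-i \langle x, \xi \rangle} \dd x \]
cannot both be very small at infinity. To quantify this, take nondecreasing functions $\omega, \eta : [0,\infty) \to [0,\infty)$ and let $\E(\omega,\eta)$ be the space of all $f \in L^2(\R^d)$ such that
\begin{equation}
\label{eq:Pointwise}
|f(x)| \lesssim e^{-\omega(|x|)} \qquad \text{and} \qquad |\widehat f(\xi)| \lesssim e^{-\eta(|\xi|)} .
\end{equation}
The basic problem is to decide whether this space is nontrivial; we refer to \cite{HJ} for its history.

Hardy \cite{Hardy} settled the case $\omega(t) = at^2/2$, $\eta(t) = bt^2/2$. The space is trivial for $ab > 1$, is spanned by a Gaussian for $ab = 1$, and has infinite dimension for $ab < 1$. Morgan \cite{Morgan} found the critical constant for conjugate powers, and Sedletski\v{\i} \cite{Sed} did so for regularly varying weights. For convex $\omega$ with convex conjugate $\omega^*$, the Beurling--H\"ormander theorem \cite{HorB} says that $fe^{\omega}$ and $\widehat f e^{\omega^*}$ are both integrable only if $f = 0$.

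The problem was recently taken up by Neyt \cite{Neyt} in terms of the \emph{uncertainty threshold} $\Phi_{(\omega,\eta)} \in [0,\infty]$. This is the supremum of the products $ab$ for which some nonzero $f \in L^2(\R)$ satisfies
\begin{equation}
\label{eq:Integral}
\int_{\R} |f(x)| e^{\omega(a|x|)} \dd x < \infty \qquad \text{and} \qquad \int_{\R} |\widehat f(\xi)| e^{\eta(b|\xi|)} \dd \xi < \infty ,
\end{equation}
with $\sup \emptyset = 0$. Put $\varpi(t) = t \int_1^t \omega(s) s^{-2} \dd s$ for $t \geq 1$, and $\varpi(t)=0$ for $t<1$. It is shown in \cite{Neyt} that $0 < \Phi_{(\omega,\varpi^*)} < \infty$ for moderate quasianalytic weight functions $\omega$, with upper and lower bounds. Two questions are left open there. The value of the threshold is obtained only for regularly varying weights, and the behavior at the threshold only for pure powers. We answer both, for pairs of weights that need not be related to each other. The class of weight functions is that of \cite{Neyt}.

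\begin{definition}
A \emph{weight function} is a continuous nondecreasing function $\omega : [0,\infty) \to [0,\infty)$ such that $\omega(0) = 0$, $\log t = o(\omega(t))$, and $y \mapsto \omega(e^y)$ is convex. It \emph{dominates a power} if $t^\delta = O(\omega(t))$ as $t \to \infty$ for some $\delta > 0$. Its \emph{Young conjugate} is
\[ \omega^\sharp(\sigma) = \sup_{t > 0} \, [\sigma \log t - \omega(t)] , \qquad \sigma \geq 0 . \]
\end{definition}

All moderate and all convex weight functions dominate a power. No upper bound on the growth is imposed.

The Fourier transform will enter through a single function on $\C$, which does not depend on the weights or on the dimension. For $s = \sigma + i\tau$, set
\begin{equation}
\label{eq:L}
\LL(s) = \frac{|\sigma|}{2} \log \frac{|s|}{e} - \frac{|\tau|}{2} \arctan \frac{|\tau|}{|\sigma|} ,
\end{equation}
extended by continuity to $\sigma = 0$. With $\sigma_\pm = \max\{\pm\sigma, 0\}$, we define
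\begin{equation}
\label{eq:W}
W(s) = \omega^\sharp(\sigma_+) + \eta^\sharp(\sigma_-) - \LL(s) .
\end{equation}
We write $\int_\T$ for the normalized integral over the circle and $\widetilde u$ for the conjugate function of $u$. Our main result is the following criterion.

\begin{theorem}
\label{t:Criterion}
Let $\omega$ and $\eta$ be weight functions that dominate a power, and let $d \geq 1$. The following are equivalent:
\begin{itemize}
\item[(a)] Some nonzero $f \in L^2(\R^d)$ satisfies \eqref{eq:Pointwise}.
\item[(b)] There is a constant $C$ such that every real trigonometric polynomial $u$ with mean zero satisfies
\[ \int_\T \LL(u + i \widetilde u) \leq \int_\T \big[ \omega^\sharp(u_+) + \eta^\sharp(u_-) \big] + C . \]
\item[(c)] There is a subharmonic function $v \not\equiv -\infty$ on $\C$ with $v \leq W$.
\end{itemize}
\end{theorem}

The same two weights appear in all three statements. In particular, the criterion detects that Hardy's critical pair admits a solution, and that it ceases to do so when an increment tending to infinity, however slowly, is added to one weight. We are not aware of an earlier condition for general pairs of weights that is necessary and sufficient in this sense. Condition (b) is variational, and we do not claim a closed form for it.

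The theorem determines the threshold. For real $C$, put
\[ \Lambda(C) = \inf_u \frac{C + 2 \int_\T W(u + i\widetilde u)}{\int_\T |u|} , \]
where $u$ runs over the nonzero real trigonometric polynomials with mean zero. We abbreviate $\omega_a = \omega(a\,\cdot)$.

\begin{theorem}
\label{t:Threshold}
Let $\omega$ and $\eta$ be weight functions that dominate a power. Then
\[ \log \Phi_{(\omega,\eta)} = \lim_{C \to \infty} \Lambda(C) . \]
When $ab = \Phi_{(\omega,\eta)} \in (0,\infty)$, the space $\E(\omega_a,\eta_b)$ is nontrivial if and only if $\Lambda$ is eventually constant.

The threshold of an arbitrary pair of weight functions equals that of the pair $\max\{\omega, \sqrt t\}$, $\max\{\eta, \sqrt t\}$, to which the formula applies.
\end{theorem}

Another consequence is that the existence of a solution does not depend on Planck's constant.

\begin{corollary}
\label{c:Planck}
Let $\omega$ and $\eta$ be weight functions that dominate a power, and let $c > 0$. Then $\E(\omega,\eta)$ is nontrivial if and only if $\E(c\,\omega_{1/\sqrt c}, c\,\eta_{1/\sqrt c})$ is. In particular, $\Phi_{(c\omega,c\eta)} = \Phi_{(\omega,\eta)}/c$.
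\end{corollary}

\subsection{Rigidity and the behavior at the threshold}

Write $\gamma_\alpha(x) = e^{-\alpha|x|^2/2}$. Hardy's critical case has several delicate features. The space of solutions is nonzero and finite-dimensional. Its dimension changes with polynomial factors \cite{Hardy,BDJ}. It becomes trivial when the pointwise bounds are replaced by $L^p$ bounds \cite{CP}; see also \cite{ST}. We show that these phenomena occur only for Gaussians.

Let $\E^+(\omega,\eta)$ consist of the $f \in L^2(\R^d)$ such that, for some $N \geq 0$,
\begin{equation}
\label{eq:Eplus}
\int_{\R^d} \frac{|f(x)| e^{\omega(|x|)}}{(1+|x|)^N} \dd x + \int_{\R^d} \frac{|\widehat f(\xi)| e^{\eta(|\xi|)}}{(1+|\xi|)^N} \dd \xi < \infty .
\end{equation}
Let $\E^-(\omega,\eta)$ consist of those for which, for every $N$,
\[ |f(x)| \lesssim (1+|x|)^{-N} e^{-\omega(|x|)} \qquad \text{and} \qquad |\widehat f(\xi)| \lesssim (1+|\xi|)^{-N} e^{-\eta(|\xi|)} . \]
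Any space defined by weighted $L^p$ and $L^q$ norms with additional polynomial factors lies between $\E^-$ and $\E^+$. This includes $\E$.

\begin{theorem}
\label{t:Trichotomy}
Let $\omega$ and $\eta$ be weight functions that dominate a power. Exactly one of the following holds, and which one does not depend on $d$.
\begin{itemize}
\item[(I)] $\E^+(\omega,\eta) = \{0\}$.
\item[(II)] $\E^-(\omega,\eta)$ is dense in $L^2(\R^d)$.
\item[(III)] $\E^-(\omega,\eta) = \{0\}$, and there are $\alpha > 0$ and $n \in \Z$ such that
\[ \E^+(\omega,\eta) = \{ P\gamma_\alpha \mid P \text{ a polynomial} \} , \qquad \E(\omega,\eta) = \{ P\gamma_\alpha \mid \deg P \leq n \} . \]
\end{itemize}
\end{theorem}

Thus, as soon as \eqref{eq:Pointwise} has one solution that is not a polynomial multiple of a Gaussian, it has a dense set of solutions that beat both bounds by every power. The statement about finite dimension needs no convexity at all.

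\begin{theorem}
\label{t:Rigidity}
Let $\omega, \eta : [0,\infty) \to [0,\infty)$ be nondecreasing. Suppose that $\omega(2t) - \omega(t) \to \infty$ and $\log^2 t = o(\omega(t))$, and likewise for $\eta$. If $\E(\omega,\eta)$ is nonzero and finite-dimensional, then it equals $\{ P\gamma_\alpha \mid \deg P \leq n \}$ for some $\alpha > 0$ and $n \geq 0$.
\end{theorem}

Finally, we make the behavior at the threshold explicit for the pairs studied in \cite{Neyt}. We say that a weight function $\omega$ has \emph{local index} $p + \varepsilon$ if, for large $t$, it is $C^1$ and
\[ \frac{t\omega'(t)}{\omega(t)} = p + \varepsilon(t) , \]
where $\varepsilon(t) \to 0$, $\varepsilon$ has constant sign, and $|\varepsilon|$ is slowly varying. Such an $\omega$ is regularly varying. If it is convex and $p > 1$, then by \cite[Theorem 4.8]{Neyt}
\begin{equation}
\label{eq:RegVarThreshold}
\Phi_{(\omega,\varpi^*)} = (p-1)^{-1/p} \Big[ \sin \frac{\pi(\rho - 1)}{2} \Big]^{1/\rho} , \qquad \rho = \min\Big\{p, \frac{p}{p-1}\Big\} .
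\end{equation}

\begin{theorem}
\label{t:RegVar}
Let $\omega$ be a convex weight function with local index $p + \varepsilon$, where $p > 1$, and let $ab = \Phi_{(\omega,\varpi^*)}$. The pair $(\omega_a, (\varpi^*)_b)$ is in case \textup{(II)} if $\varepsilon < 0$ and in case \textup{(I)} if $\varepsilon > 0$.
\end{theorem}

For instance, let $\omega(t) = t^p \log^\ell t$ for large $t$. At the threshold, the solutions of \eqref{eq:Integral} with $\eta = \varpi^*$ are dense when $\ell < 0$, and only the zero solution exists when $\ell > 0$.

\subsection{Proof strategy and structure of this paper}

The usual approach is to extend $f$ to an entire function. That extension only sees the convex minorant of $\eta$. We use the Mellin transform instead. After division by a Gamma factor, the Mellin transforms of $f$ and $\widehat f$ glue to one entire function $F$. The decay of $f$ bounds $F$ in the right half-plane, and the decay of $\widehat f$ bounds it in the left half-plane. Up to polynomial factors, the two bounds together read $\log|F| \leq W$.

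It remains to remove these factors. If a subharmonic minorant of $W$ has infinite Riesz mass, we discard a sparse part of the mass and gain every power. If the mass is finite, the minorant is essentially linear, and linear functions correspond to Gaussians. For these the comparison is exact, because the restriction of $\LL$ to $[0,\infty)$ is the Young conjugate of $t^2/2$.

Several ingredients are known. Mellin transforms were applied to Beurling's theorem by Hedenmalm \cite{Hed} and Gao \cite{Gao}. They are combined with harmonic majorization in a strip in recent work on sign uncertainty, see \cite{Edwin}; compare also Mandelbrojt's duality principle \cite{Man}. Describing the existence of entire functions under a majorant through subharmonic minorants and Jensen measures is a method developed by Koosis \cite{KoosisBM} and Khabibullin \cite{Khab}, among others. We use it through theorems of H\"ormander \cite{HorSCV}, Poletsky \cite{Pol}, and Bu and Schachermayer \cite{BS}. The proof of Theorem \ref{t:RegVar} is a second-order version of the classical argument by canonical products and the Phragm\'en--Lindel\"of principle.

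Section \ref{sec:Weights} collects properties of the weights and of $W$. The passage to entire functions is made in Section \ref{sec:Mellin}, and subharmonic minorants are studied in Section \ref{sec:Minorants}. Section \ref{sec:Proofs} contains the proofs of the general results, and Section \ref{sec:RegVar} that of Theorem \ref{t:RegVar}.

\section{Weight functions}
\label{sec:Weights}

In Sections \ref{sec:Weights}--\ref{sec:Minorants}, $\omega$ and $\eta$ are weight functions that dominate a power. We write $s = \sigma + i\tau$ and $\lambda(s) = \log(2+|s|)$. The letter $C$ denotes constants that may change from line to line.

The function $\omega^\sharp$ is finite, convex and continuous on $[0,\infty)$, with $\omega^\sharp(0) = 0$ and $\omega^\sharp \geq -\omega(1)$. Since $\omega(e^y)$ is convex and nondecreasing,
\begin{equation}
\label{eq:Inversion}
\omega(t) = \sup_{\sigma \geq 0} \, [\sigma \log t - \omega^\sharp(\sigma)] , \qquad t > 0 .
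\end{equation}

\begin{lemma}
\label{l:Weights}
The following statements hold.
\begin{itemize}
\item[$(i)$] $\omega^\sharp(\sigma) \leq C(1+\sigma)\lambda(\sigma)$.
\item[$(ii)$] For each $J > 0$, $|\omega^\sharp(\sigma + j) - \omega^\sharp(\sigma)| \leq C_J \lambda(\sigma)$ whenever $0 \leq j \leq J$.
\item[$(iii)$] If $0 < a' < a$, then $\log t = o(\omega(at) - \omega(a't))$.
\end{itemize}
\end{lemma}

\begin{proof}
Statement $(i)$ follows from $\omega(t) \geq ct^\delta - C$. For $\sigma \geq 1$, the slopes of $\omega^\sharp$ on $[\sigma,\sigma+J]$ lie between those of its chords over $[0,1]$ and over $[\sigma+J, 2\sigma+2J]$. With $(i)$, this gives $(ii)$; the case $\sigma \leq 1$ is trivial. For $(iii)$, convexity in $\log t$ gives
\[ \omega(at) - \omega(a't) \geq \log\frac{a}{a'} \cdot \frac{\omega(a't) - \omega(1)}{\log(a't)} , \qquad a't > 1 . \qedhere \]
\end{proof}

\begin{lemma}
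\label{l:W}
The function $W$ is continuous and $W(\bar s) = W(s)$. Moreover:
\begin{itemize}
\item[$(i)$] $W(s) \leq C(1+|s|)\lambda(s)$, and $|W(w) - W(s)| \leq C\lambda(s)$ for $|w - s| \leq 1$.
\item[$(ii)$] $0 \leq W(\sigma + i\tau) - W(\sigma) \leq \pi|\tau|/4$.
\item[$(iii)$] Let $c \in \R$ and $\alpha = e^{-2c}$. Then $W(\sigma) - c\sigma$ is bounded below on $\R$ if and only if $\gamma_\alpha \in \E(\omega,\eta)$.
\end{itemize}
\end{lemma}

\begin{proof}
With $S = |\sigma| + i\tau$, we have $\LL(s) = \frac12 \re(S \log S - S)$. Hence $|\nabla\LL| = \frac12 |\log S|$ and $\partial_\tau \LL = -\frac12 \arg S$ off the imaginary axis. Together with Lemma \ref{l:Weights}, this gives $(i)$ and $(ii)$.

The Young conjugates of $\alpha t^2/2$ and $t^2/(2\alpha)$ are $\LL(\sigma) + c\sigma$ and $\LL(\sigma) - c\sigma$. By \eqref{eq:Inversion}, the function $W(\sigma) - c\sigma$ is therefore bounded below exactly when $\omega(t) \leq \alpha t^2/2 + C$ and $\eta(t) \leq t^2/(2\alpha) + C$. As $\widehat{\gamma_\alpha}$ is a multiple of $\gamma_{1/\alpha}$, this is $(iii)$.
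\end{proof}

\begin{remark}
Let $(A_j)$ be a log-convex sequence with $A_0 = 1$ and $A_j^{1/j} \to \infty$, and let $\omega(t) = \sup_j \log(t^j/A_j)$. Then $\omega^\sharp$ is the piecewise linear interpolant of $\log A_j$. Theorem \ref{t:Criterion} thus also decides when a nonzero $f$ satisfies $\| |x|^j f \|_\infty \lesssim A_j$ and $\| |\xi|^j \widehat f \|_\infty \lesssim M_j$, for two given such sequences that are $O(j!^C)$.
\end{remark}

We shall use two classical facts; see \cite[Chapter IV]{Koosis}. Recall that $\omega$ is called \emph{quasianalytic} if $\int_1^\infty \omega(t) t^{-2} \dd t = \infty$.

\begin{lemma}
\label{l:QA}
If $\omega$ is not quasianalytic, there is a nonzero continuous function $\chi$ with compact support in $\R^d$ such that $|\widehat\chi(\xi)| \lesssim e^{-\omega(|\xi|)}$. If $\omega$ is quasianalytic, $\psi e^{\omega(|\cdot|)} \in L^1(\R^d)$, and all moments of $\psi$ vanish, then $\psi = 0$.
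\end{lemma}

\begin{proof}
The first statement is classical for $d = 1$. In general, take a tensor product of functions associated with $\omega(\sqrt d\,t)$.

For the second, the restriction of $\widehat\psi$ to a line through the origin is flat at the origin, and its $j$th derivative is bounded by $Ce^{\omega^\sharp(j)}$. Since $\omega^\sharp(\lfloor\sigma\rfloor) \leq \omega^\sharp(\sigma) + \omega(1)$, we get from \eqref{eq:Inversion} that
\[ \sup_{j = 0, 1, 2, \ldots} [j\log t - \omega^\sharp(j)] \geq \omega(t) - \log t - \omega(1) , \qquad t \geq 1 . \]
The Denjoy--Carleman theorem, in Ostrowski's form, gives $\widehat\psi = 0$.
\end{proof}

\section{Fourier pairs and entire functions}
\label{sec:Mellin}

In this section we turn both decay conditions into a bound for a single entire function. Put
\[ \M g(z) = \int_0^\infty g(r) r^{z-1} \dd r \qquad \text{and} \qquad \Gamma_*(z) = 2^{z/2-1}\Gamma(z/2) . \]
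The Mellin transform of $e^{-\alpha r^2/2}$ is $\alpha^{-z/2}\Gamma_*(z)$. By Stirling's formula, locally uniformly in $c > 0$,
\begin{equation}
\label{eq:Stirling}
\log|\Gamma_*(c+s)| = \LL(s) + O(\lambda(s)) , \qquad \re s \geq 0 .
\end{equation}

Fix an orthonormal basis of $L^2(\mathbb{S}^{d-1})$ consisting of real homogeneous harmonic polynomials. Let $Y$ be one of them, of degree $k$, and set $D = d + 2k$. For $k < \re z < k + d$, we have in $\S'(\R^d)$ \cite[Chapter IV, \S 4]{SW}
\begin{equation}
\label{eq:Homogeneous}
\big( Y(x)|x|^{-z} \big)^{\wedge}(\xi) = (2\pi)^{d/2} (-i)^k \, \frac{\Gamma_*(D-z)}{\Gamma_*(z)} \, Y(\xi) |\xi|^{z-D} .
\end{equation}
With $f \in \S(\R^d)$ we associate
\[ g(r) = r^{-k} \int_{\mathbb{S}^{d-1}} f(r\theta) Y(\theta) \dd\theta , \qquad h(r) = \frac{i^k r^{-k}}{(2\pi)^{d/2}} \int_{\mathbb{S}^{d-1}} \widehat f(r\theta) Y(\theta) \dd\theta , \]
and we call $f_Y(x) = Y(x) g(|x|)$ the \emph{$Y$-component} of $f$. We say that an entire function $F$ is \emph{admissible} if the two functions
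\begin{equation}
\label{eq:GH}
G(z) = \Gamma_*(z) F(z - D/2) \qquad \text{and} \qquad H(z) = \Gamma_*(z) F(D/2 - z)
\end{equation}
are $O(|z|^{-K})$, for every $K$, in each strip $0 < c_1 \leq \re z \leq c_2$.

\begin{lemma}
\label{l:Mellin}
The following statements hold.
\begin{itemize}
\item[$(i)$] For $f \in \S(\R^d)$ there is an admissible $F = F_Y f$ such that $\M g = G$ and $\M h = H$ on $\re z > 0$.
\item[$(ii)$] Let $F$ be admissible, and let $g$ and $h$ be the inverse Mellin transforms of $G$ and $H$. Then $f(x) = Y(x) g(|x|)$ belongs to $\S(\R^d)$, and
\[ \widehat f(\xi) = (2\pi)^{d/2}(-i)^k Y(\xi) h(|\xi|) . \]
\item[$(iii)$] If $F_Y f(s) = Q(s) e^{cs}$ with $Q$ a polynomial and $c$ real, then $f_Y$ is a polynomial multiple of $\gamma_\alpha$, where $\alpha = e^{-2c}$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Polynomials of degree less than $k$ are orthogonal to $Y$ on spheres. Thus $g$ and $h$ are smooth on $[0,\infty)$, with rapidly decreasing derivatives. Their Mellin transforms are holomorphic on $\re z > 0$ and decrease rapidly in strips. For $k < \re z < k+d$, we have $\M g(z) = \int f(x) Y(x) |x|^{z-D} \dd x$. Parseval's formula and \eqref{eq:Homogeneous} give
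\[ \frac{\M g(z)}{\Gamma_*(z)} = \frac{\M h(D-z)}{\Gamma_*(D-z)} . \]
The two sides are holomorphic on $\re z > 0$ and $\re z < D$, respectively. They glue to the entire function $F(z - D/2)$.

$(ii)$ Shifting the line of integration shows that $g(r)$ and $h(r)$ are $O(r^{-c})$ on $(0,\infty)$ for every $c > 0$. Write
\[ f(x) = \frac{1}{2\pi i} \int_{\re z = D/2} G(z) Y(x) |x|^{-z} \dd z . \]
Applying \eqref{eq:Homogeneous} and replacing $z$ by $D - z$ gives the formula for $\widehat f$. All absolute moments of $f$ and $\widehat f$ are finite, and this implies $f \in \S(\R^d)$; compare \cite{CCK}.

$(iii)$ Here $\M g(z)$ is a polynomial times $\alpha^{-z/2}\Gamma_*(z)$. So $g$ is a linear combination of the functions $(r\partial_r)^j e^{-\alpha r^2/2}$.
\end{proof}

In particular, the Fourier transform of $f_Y$ is the $Y$-component of $\widehat f$. Taking components therefore preserves \eqref{eq:Pointwise}, and it preserves \eqref{eq:Eplus} with the same $N$.

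\begin{lemma}
\label{l:UpperBound}
If $f \in \E^+(\omega,\eta)$, then $f \in \S(\R^d)$ and $\log|F_Y f| \leq W + C\lambda$, where $C$ depends on $f$ and $Y$.
\end{lemma}

\begin{proof}
The absolute moments of $f$ and $\widehat f$ are finite, so $f \in \S(\R^d)$. For $\sigma \geq 0$, condition \eqref{eq:Eplus} gives
\begin{equation}
\label{eq:MellinBound}
|\M g(D/2 + s)| \lesssim 1 + \int_{|x| \geq 1} |f(x)| |x|^{\sigma - d/2} \dd x \lesssim e^{\omega^\sharp(\sigma + N)} .
\end{equation}
Lemma \ref{l:Weights}$(ii)$ and \eqref{eq:Stirling} yield the claim for $\sigma \geq 0$. For $\sigma \leq 0$, use $h$ and $\eta$.
\end{proof}

We now go in the opposite direction.

\begin{proposition}
\label{p:Dense}
Suppose that a nonzero entire function $F$ satisfies
\[ |F(s)| \leq C_K (2+|s|)^{-K} e^{W(s)} \qquad \text{for every } K . \]
Then $\E^-(\omega,\eta)$ is dense in $L^2(\R^d)$.
\end{proposition}

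\begin{proof}
Take $Y$ constant, so that $D = d$. By \eqref{eq:Stirling} and Lemma \ref{l:W}$(i)$, the function $F$ is admissible, and
\[ |G(d/2 + s)| \leq C_K (2+|s|)^{-K} e^{\omega^\sharp(\sigma)} , \qquad \sigma \geq 0 . \]
Let $f \neq 0$ be given by Lemma \ref{l:Mellin}$(ii)$. Fix integers $j, J \geq 0$. We integrate over $\re z = d/2 + \sigma + J$ in the inversion formula. For $r \geq 1$ and $K$ large, Lemma \ref{l:Weights}$(ii)$ gives
\[ |(r\partial_r)^j g(r)| \lesssim r^{-J-\sigma} e^{\omega^\sharp(\sigma+J)} (2+\sigma)^{j+2-K} \lesssim r^{-J} r^{-\sigma} e^{\omega^\sharp(\sigma)} , \]
uniformly in $\sigma \geq 0$. By \eqref{eq:Inversion}, the infimum of the right-hand side over $\sigma$ is $r^{-J} e^{-\omega(r)}$. The same argument applies to $h$ and $\eta$. Hence $x^\kappa \partial^\beta f \in \E^-(\omega,\eta)$ for all multi-indices $\kappa$ and $\beta$.

Suppose that both weights are quasianalytic, and that $\psi \in L^2(\R^d)$ is orthogonal to all these functions. Lemma \ref{l:QA} gives $\overline\psi \, \partial^\beta f = 0$ almost everywhere, for each $\beta$. If $\psi \neq 0$, then $f$ is flat at some point $x_0$. All moments of $\widehat f(\xi) e^{i\langle x_0,\xi\rangle}$ then vanish, so $f = 0$ by Lemma \ref{l:QA}. This contradiction proves density.

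Suppose instead that one of the weights, say $\eta$, is not quasianalytic. Take $\chi$ as in Lemma \ref{l:QA} for $\eta$. The functions $\chi * \psi$ with $\psi \in C_c^\infty(\R^d)$ belong to $\E^-(\omega,\eta)$. They are dense, because $\widehat\chi \neq 0$ almost everywhere.
\end{proof}

\section{Subharmonic minorants}
\label{sec:Minorants}

By a \emph{minorant} of a function on $\C$ we mean a subharmonic function below it that is not identically $-\infty$. We first record two known tools.

\begin{lemma}
\label{l:Hormander}
For every subharmonic $v \not\equiv -\infty$ on $\C$ there is a nonzero entire function $F$ with
\[ |F(s)| \lesssim (1+|s|)^3 \exp \sup_{|w - s| \leq 1} v(w) . \]
\end{lemma}

\begin{proof}
By \cite[Theorems 4.4.4 and 4.4.5]{HorSCV}, some entire $F \neq 0$ makes $|F|^2 e^{-2v} (1+|s|^2)^{-3}$ integrable on $\C$. Apply the mean value inequality to $|F|^2$ on unit discs.
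\end{proof}

\begin{lemma}
\label{l:Duality}
Conditions \textup{(b)} and \textup{(c)} of Theorem \ref{t:Criterion} are equivalent.
\end{lemma}

\begin{proof}
Set $V(s) = \inf \int_\T W \circ P$, where $P$ runs over the polynomials with $P(0) = s$. Condition (b) says that $V(0) > -\infty$. Since $W$ is continuous, the theorem of Poletsky \cite{Pol} and Bu--Schachermayer \cite{BS} shows that $V$ is subharmonic or identically $-\infty$. Clearly $V \leq W$. So (b) implies (c).

Conversely, let $v$ be a minorant of $W$. Replacing $v$ in the unit disc by its Poisson integral, we obtain a minorant $v_1$ of $W + C$ that is finite at $0$. If $P(0) = 0$, then $v_1(0) \leq \int_\T v_1 \circ P \leq \int_\T W \circ P + C$.
\end{proof}

We call $W$ \emph{flexible} if there is a subharmonic $v \not\equiv -\infty$ such that $v \leq W - K\lambda + C_K$ for every $K$. Lemmas \ref{l:Hormander} and \ref{l:W}$(i)$, together with Proposition \ref{p:Dense}, show that
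\begin{equation}
\label{eq:Flexible}
W \text{ is flexible} \quad \Longrightarrow \quad \E^-(\omega,\eta) \text{ is dense in } L^2(\R^d) .
\end{equation}
The next result is the reason why nothing is lost in Theorem \ref{t:Criterion}.

\begin{proposition}
\label{p:Dichotomy}
Let $N \geq 0$, and let $v$ be a minorant of $W + N\lambda$ with Riesz measure $\mu = \Delta v / 2\pi$.
\begin{itemize}
\item[$(i)$] If $\mu(\C) = \infty$, then $W$ is flexible.
\item[$(ii)$] If $\mu(\C) < \infty$ and $N = 0$, then $\E(\omega,\eta)$ contains a Gaussian $\gamma_\alpha$.
\end{itemize}
\end{proposition}

\begin{proof}
For a function $q$, we denote by $\bar q(s)$ its mean over the unit disc centered at $s$.

$(i)$ Put $R_1 = 2$. Given $R_j$, choose $R_j'$ such that the annulus $\{R_j \leq |w| \leq R_j'\}$ has $\mu$-measure at least $1$, and put $R_{j+1} = 4R_j'$. Let $\mu_j \leq \mu$ be a probability measure on this annulus. Since $\sum 1/R_j < \infty$, the function
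\[ q(s) = \sum_{j \geq 1} \int \log|1 - s/w| \dd\mu_j(w) \]
is subharmonic, with Riesz measure $\sum \mu_j \leq \mu$. So $v - q$ agrees almost everywhere with a subharmonic function $v_1 \not\equiv -\infty$. By Lemma \ref{l:W}$(i)$,
\[ v_1 \leq \bar v - \bar q \leq W + C\lambda - \bar q . \]

The mean of $\log|1 - \cdot/w|$ over the unit disc centered at $s$ is at least $\log|1 - s/w|$, and it is also at least $-\frac12 - \log|w|$. Let $K \geq 1$ and $|s| \geq 2R_K'$. We estimate $\bar q(s)$ from below in three ranges.
\begin{itemize}
\item For $|w| \leq |s|/2$, the mean is at least $\log(|s|/2|w|) \geq 0$. The measures $\mu_1, \ldots, \mu_K$ alone contribute at least $K\log|s| - C_K$.
\item The range $|s|/2 < |w| < 2|s|$ meets at most one annulus. It contributes at least $-\frac12 - \log(2|s|)$.
\item For $|w| \geq 2|s|$, the mean is at least $-2|s|/|w|$. This range contributes at least $-3$.
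\end{itemize}
Hence $\bar q(s) \geq (K-1)\log|s| - C_K$ for $|s| \geq 2R_K'$. As $v_1$ is locally bounded above and $K$ is arbitrary, $W$ is flexible.

$(ii)$ Write $v = q + \ell$, where $\ell$ is harmonic on $\C$ and
\[ q(s) = \int \big( \log|s - w| - \log_+|w| \big) \dd\mu(w) . \]
Consider the mean of the kernel over the unit disc centered at $s$, or over the segment $[s-i, s+i]$. In both cases it is at least
\[ \log_+|s-w| - \log_+|w| - C \geq -\log_+|s| - C . \]
For fixed $w$, it is asymptotic to $\log|s|$ as $s \to \infty$. By Fatou's lemma, both means of $q$, divided by $\log|s|$, have lower limit at least $\mu(\C)$. If $\mu = 0$, then $q = 0$. In either case, both means of $q$ are bounded below on $\C$.

The means over discs give $\ell(s) = \bar v(s) - \bar q(s) \leq C(1+|s|)\lambda(s)$. Therefore $\ell$ is affine, say $\ell(s) = c\sigma + c'\tau + c''$. Now average the inequality $q + \ell \leq W$ over $[\sigma - i, \sigma + i]$. By Lemma \ref{l:W}$(ii)$, we get $c\sigma \leq W(\sigma) + C$ for all real $\sigma$. Lemma \ref{l:W}$(iii)$ finishes the proof.
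\end{proof}

\section{The exact uncertainty principle}
\label{sec:Proofs}

We can now prove the general results of the Introduction. For nondecreasing $\omega, \eta$ and $\alpha > 0$, let $n(\alpha) \in \Z \cup \{\pm\infty\}$ be the supremum of the integers $j$ for which
\[ t^j e^{\omega(t) - \alpha t^2/2} \qquad \text{and} \qquad t^j e^{\eta(t) - t^2/(2\alpha)} \]
are both bounded on $[1,\infty)$. Let $P$ be a nonzero polynomial. The Fourier transform of $P\gamma_\alpha$ is $P_1\gamma_{1/\alpha}$ with $\deg P_1 = \deg P$. It follows that
\begin{equation}
\label{eq:GaussInE}
P\gamma_\alpha \in \E \iff \deg P \leq n(\alpha) , \qquad\quad P\gamma_\alpha \in \E^- \iff n(\alpha) = \infty .
\end{equation}
Also $P\gamma_\alpha \in \E^+$ if $n(\alpha) > -\infty$. Conversely, if $P\gamma_\alpha$ satisfies \eqref{eq:Eplus}, then integrating only over the shells $t \leq |x| \leq t + 1/t$ gives
\begin{equation}
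\label{eq:DegreeBound}
n(\alpha) \geq \deg P - N - 1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:Trichotomy}]
The three cases exclude each other. If $W$ is flexible, then (II) holds by \eqref{eq:Flexible}. It also holds if $n(\alpha) = \infty$ for some $\alpha$, by \eqref{eq:GaussInE} and the completeness of the Hermite functions. Assume from now on that neither is the case, and that $\E^+ \neq \{0\}$. We prove (III).

Let $\mathcal{F}$ be the vector space of entire functions $F$ with $\log|F| \leq W + C\lambda$ for some $C$. By Proposition \ref{p:Dichotomy}$(i)$, each nonzero $F \in \mathcal{F}$ has finitely many zeros. It has order at most $1$ by Lemma \ref{l:W}$(i)$. Hadamard's theorem gives $F(s) = Q(s)e^{cs}$ with $Q$ a polynomial. A sum of two such functions with different exponents is not of this form, so $c$ is the same for all $F$. It is real, because $\mathcal{F}$ is invariant under $F \mapsto \overline{F(\bar s)}$. Put $\alpha = e^{-2c}$.

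Let $f \neq 0$ satisfy \eqref{eq:Eplus}. By Lemmas \ref{l:UpperBound} and \ref{l:Mellin}$(iii)$, each nonzero component $f_Y$ equals $P_Y\gamma_\alpha$ for a polynomial $P_Y$. By \eqref{eq:DegreeBound}, the number $n(\alpha)$ is finite and
\[ \deg Y \leq \deg P_Y \leq n(\alpha) + N + 1 . \]
Only finitely many components are therefore nonzero, and $f$ is a polynomial multiple of $\gamma_\alpha$. With \eqref{eq:GaussInE}, this is (III) for $n = n(\alpha)$.

We have shown that (II) holds exactly when $W$ is flexible or some $n(\alpha)$ is $\infty$. Otherwise, (III) holds exactly when some $n(\alpha)$ is finite. These conditions do not involve $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Criterion}]
By Lemma \ref{l:Duality}, it suffices to show that (a) and (c) are equivalent. If (c) holds, then Proposition \ref{p:Dichotomy} and \eqref{eq:Flexible} give (a).

Assume (a). If $W$ is flexible, then (c) is clear. If it is not, the preceding proof shows that $n(\alpha) \geq 0$ for some $\alpha = e^{-2c}$, that is, $\gamma_\alpha \in \E(\omega,\eta)$. By Lemma \ref{l:W}$(ii)$ and $(iii)$, the harmonic function $c\sigma - C$ is then a minorant of $W$.
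\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Threshold}]
Let $d = 1$, $a' < a$ and $b' < b$. By Lemma \ref{l:Weights}$(iii)$, every element of $\E(\omega_a,\eta_b)$ satisfies \eqref{eq:Integral} for $a'$ and $b'$. Conversely, suppose that \eqref{eq:Integral} has a nonzero solution for $a$ and $b$. Then $(\omega_a,\eta_b)$ is in case (II) or (III). In both cases $\E(\omega_{a'},\eta_{b'}) \neq \{0\}$, again by Lemma \ref{l:Weights}$(iii)$. So $\Phi_{(\omega,\eta)}$ is the supremum of the products $ab$ with $\E(\omega_a,\eta_b) \neq \{0\}$.

We have $(\omega_a)^\sharp(\sigma) = \omega^\sharp(\sigma) - \sigma\log a$. If $u$ has mean zero, then $\int_\T u_+ = \int_\T u_- = \frac12\int_\T|u|$. Condition (b) for $(\omega_a,\eta_b)$ thus reads
\[ \log(ab) \int_\T |u| \leq C + 2\int_\T W(u + i\widetilde u) . \]
By Theorem \ref{t:Criterion}, $\E(\omega_a,\eta_b) \neq \{0\}$ if and only if $\log(ab) \leq \Lambda(C)$ for some $C$. Since $\Lambda$ is nondecreasing, the first two statements follow.

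Now let $\omega$ and $\eta$ be arbitrary weight functions, and put $\omega^\circ = \max\{\omega,\sqrt t\}$. Clearly $\Phi_{(\omega^\circ,\eta)} \leq \Phi_{(\omega,\eta)}$. By Lemma \ref{l:QA}, there is a nonzero $\chi$ with $|\chi(x)| \lesssim e^{-|x|^{2/3}}$ whose Fourier transform is continuous and compactly supported. If $f \neq 0$ satisfies \eqref{eq:Integral}, then $f\chi \neq 0$, as $\chi$ is entire. The product $f\chi$ satisfies \eqref{eq:Integral} for $(\omega^\circ,\eta)$, with the same $a$ and any smaller $b$. Hence $\Phi_{(\omega^\circ,\eta)} = \Phi_{(\omega,\eta)}$. Repeat the argument on the Fourier side.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Planck}]
The Young conjugate of $c\,\omega(t/\sqrt c)$ is $c\,\omega^\sharp(\sigma/c) + \frac\sigma2\log c$. Also $\LL(s) = c\LL(s/c) + \frac{|\sigma|}{2}\log c$. The function \eqref{eq:W} of the new pair is therefore $cW(s/c)$, which has a minorant if and only if $W$ does. Applying this to $(\omega_a,\eta_b)$ gives the identity for the thresholds.
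\end{proof}

We end this section with the rigidity theorem for weights without convexity. Here we divide by zeros directly.

\begin{proof}[Proof of Theorem \ref{t:Rigidity}]
Let $f \in \E = \E(\omega,\eta)$. Then $f \in \S(\R^d)$, and its components belong to $\E$. Fix $Y$ with $F = F_Y f \neq 0$. Suppose that $F(s_0) = 0$. The function $F(s)/(s - s_0)$ is admissible; let $f_1$, $g_1$, $h_1$ correspond to it by Lemma \ref{l:Mellin}$(ii)$. Comparing Mellin transforms for large $\re z$, we find
\[ g_1(r) = \int_1^\infty g(ry) \, y^{D/2 + s_0 - 1} \dd y , \qquad h_1(r) = -\int_1^\infty h(ry) \, y^{D/2 - s_0 - 1} \dd y . \]
Since $\omega(2t) - \omega(t) \to \infty$, for each $K$ and all large $r$ we have $e^{-\omega(ry)} \lesssim y^{-K} e^{-\omega(r)}$, uniformly in $y \geq 1$. The same holds for $\eta$. Hence $f_1 \in \E$. Distinct zeros $s_0$ give linearly independent functions, so $F$ has finitely many zeros.

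The estimate \eqref{eq:MellinBound} used no convexity, and $\log^2 t = o(\omega(t))$ implies $\omega^\sharp(\sigma) = o(\sigma^2)$. So $\log_+|F(s)| = o(|s|^2)$, and $F(s) = Q(s)e^{cs}$ by Hadamard's theorem. The same applies to $F(s) + \overline{F(\bar s)} = F_Y(f + \bar f)(s)$, which forces $c$ to be real. By Lemma \ref{l:Mellin}$(iii)$ and \eqref{eq:GaussInE}, the component $f_Y$ is a polynomial multiple of a Gaussian $\gamma_\alpha \in \E$.

If $\E$ contained $\gamma_{\alpha_1}$ and $\gamma_{\alpha_2}$ with $\alpha_1 < \alpha_2$, it would contain $\gamma_\alpha$ for all $\alpha \in [\alpha_1,\alpha_2]$. So $\alpha$ does not depend on $f$ or $Y$. Nonzero components are linearly independent, so each $f$ has finitely many of them. We conclude by \eqref{eq:GaussInE}.
\end{proof}

\section{Regularly varying weights at the threshold}
\label{sec:RegVar}

The aim of this section is Theorem \ref{t:RegVar}. By Theorem \ref{t:Trichotomy}, we may take $d = 1$. The case to which $(\omega_a,\eta_b)$ belongs depends only on $ab$, and it does not change when the two weights are exchanged.

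We first show that a weight with local index $r(t)$ behaves near $t$ like the power with exponent $r(t)$. For the facts on regular variation that we use, see \cite[Chapter 1]{BGT}. Recall that $t^{-\delta} = o(\varepsilon(t))$ for every $\delta > 0$.

\begin{lemma}
\label{l:LocalPower}
Let $\theta$ have local index $r = p + \varepsilon$, and put $\theta_0 = \theta 1_{[1,\infty)}$. For every $\delta > 0$, uniformly in $y > 0$,
\[ \frac{\theta_0(ty)}{\theta(t)} = y^{r(t)} + o(\varepsilon(t)) \big( y^{p-\delta} + y^{p+\delta} \big) , \qquad t \to \infty . \]
\end{lemma}

\begin{proof}
Write $y_* = \max\{y, 1/y\}$. Fix $t_0 \geq 1$ so large that, on $[t_0,\infty)$, we have $|\varepsilon| \leq \delta/8$ and Potter's bound for $|\varepsilon|$ holds with exponent $\delta/8$. If $ty \geq t_0$, the quotient equals $y^{r(t)} e^{I}$, where
\[ I = \int_1^y \big( \varepsilon(tx) - \varepsilon(t) \big) \frac{\mathrm{d}x}{x} . \]
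We have $|I| \leq \frac\delta4 \log y_*$. The uniform convergence theorem and Potter's bound also give $I = o(\varepsilon(t)) y_*^{\delta/4}$. Thus $e^I - 1 = o(\varepsilon(t)) y_*^{\delta/2}$, as required. If $ty < t_0$, then both the quotient and $y^{r(t)}$ are $O(y^{p-\delta} t^{-\delta/2})$.
\end{proof}

Set $A(r) = 1/\sin(\frac\pi2(r-1))$. The next result is a second-order form of Morgan's theorem.

\begin{proposition}
\label{p:SecondOrder}
Let $\theta$ have local index $r = p + \varepsilon$ with $1 < p < 2$. Let $\eta$ be a convex weight function with
\[ \eta^*(t) = \big[ K(r(t)) + o(\varepsilon(t)) \big] \theta(t) , \]
where $K$ is $C^1$ near $p$ and $K(p) = A(p)$. If $(K'(p) - A'(p))\varepsilon$ is eventually positive, then $(\theta,\eta)$ is in case \textup{(II)}. If it is eventually negative, the pair is in case \textup{(I)}.
\end{proposition}

\begin{proof}
Write points of the closed upper half-plane as $z = x + iy = i|z|e^{i\phi}$ with $|\phi| \leq \pi/2$. For $0 < r < 2$,
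\begin{equation}
\label{eq:Kernel}
\int_0^\infty \log\Big| 1 - \frac{z^2}{t^2} \Big| \, t^{r-1} \dd t = \frac{\pi |z|^r \cos r\phi}{r \sin(\pi r/2)} .
\end{equation}
For constants $c_1 > 0$ and $c_2 \in \R$, and for $t_0$ large, the function
\[ v(z) = \int_{t_0}^\infty \log\Big| 1 - \frac{z^2}{t^2} \Big| \, \big( c_1 + c_2\varepsilon(t) \big) \theta(t) \frac{\mathrm{d}t}{t} \]
is continuous and subharmonic on $\C$. It is harmonic off $\R$, and $v(\bar z) = v(z)$. We evaluate the term with $c_1$ by Lemma \ref{l:LocalPower}, and the term with $c_2$ by the regular variation of $|\varepsilon|\theta$. By \eqref{eq:Kernel}, we can choose $c_1$ and $c_2$ so that, uniformly in $\phi$,
\begin{equation}
\label{eq:Expansion}
v(z) = \theta(|z|) \Big[ \frac{A(r) + K(r)}{2} \cos r\phi + o(\varepsilon) \Big] .
\end{equation}
Here and below, $r$ and $\varepsilon$ are evaluated at $|z|$. Put $\Delta = K(r) - A(r)$, which is asymptotic to $(K'(p) - A'(p))\varepsilon$. Since $\cos(\pi r/2) = -1/A(r)$,
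\begin{equation}
\label{eq:RealAxis}
v(x) = -\theta(|x|) \Big[ 1 + \frac{\Delta}{2A(r)} + o(\varepsilon) \Big] , \qquad x \in \R .
\end{equation}
Fix $\phi_0 \in (\pi/2p, \pi/2)$. By Lemma \ref{l:LocalPower},
\begin{equation}
\label{eq:EtaStar}
\eta^*(y) = \theta(|z|) \big[ K(r) \cos^r \phi + o(\varepsilon) \big] , \qquad |\phi| \leq \phi_0 .
\end{equation}

Suppose that $\Delta > 0$. We have $\cos r\phi \leq \cos^r\phi$, and $\cos r\phi$ is negative and bounded away from $0$ for $|\phi| \geq \phi_0$. So for some $c > 0$ and all large $|x|$ and $|z|$,
\[ v(x) \leq -\theta(|x|) - c|\varepsilon|\theta(|x|) , \qquad v(z) \leq \eta^*(|y|) - c|\varepsilon|\theta(|z|) . \]
The right-hand side of \eqref{eq:Expansion} is unchanged when $z$ moves by a bounded amount. These bounds therefore also hold for the suprema of $v$ over discs of radius $2$. By Lemma \ref{l:Hormander} and the Cauchy inequalities, there is an entire $f \neq 0$ such that, for all $j$ and $N$,
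\[ |f(x)| \lesssim (1+|x|)^{-N} e^{-\theta(|x|)} , \qquad |f^{(j)}(x+iy)| \lesssim (1+x^2)^{-1} e^{\eta^*(|y|)} . \]
Shifting the contour gives $|\xi^j \widehat f(\xi)| \lesssim \inf_{y \geq 0} e^{\eta^*(y) - y|\xi|} = e^{-\eta(|\xi|)}$. Thus $f \in \E^-(\theta,\eta)$, and we are in case (II).

Suppose that $\Delta < 0$. Since $t^2 = o(\eta(t))$, case (III) is impossible. It suffices to show that each $f \in \E(\theta,\eta)$ vanishes. Such an $f$ is entire, with $|f(x+iy)| \lesssim e^{\eta^*(|y|+1)}$. The function $w = \log|f| - v$ is subharmonic in the upper half-plane, and $w(z) \leq C(1+|z|)^{p'}$ for some $p' < 2$. By \eqref{eq:RealAxis}, $w \leq C_0$ on $\R$. By \eqref{eq:Expansion},
\[ w(iy) \leq \theta(y) \big[ \Delta/2 + o(\varepsilon) \big] , \qquad \text{so} \qquad w(iy)/y \to -\infty . \]
For any $M > 0$, the Phragm\'en--Lindel\"of principle in the two quadrants shows that $w + My$ is bounded above. It is then at most $C_0$ in the half-plane. Letting $M \to \infty$ gives $f = 0$.
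\end{proof}

\begin{proof}[Proof of Theorem \ref{t:RegVar}]
Let $r = p + \varepsilon$ be the local index of $\omega$, and let $\Phi$ be the number \eqref{eq:RegVarThreshold}. Since $\varpi(t) = \int_0^1 \omega_0(ty) y^{-2} \dd y$, where $\omega_0 = \omega 1_{[1,\infty)}$, Lemma \ref{l:LocalPower} gives
\begin{equation}
\label{eq:Varpi}
\varpi(t) = \Big[ \frac{1}{r(t) - 1} + o(\varepsilon(t)) \Big] \omega(t) .
\end{equation}
Note also that $A'(r)/A(r) = -\frac\pi2 \cot(\frac\pi2(r-1))$.

\emph{Case $p < 2$.} Take $a = 1$, $b = \Phi$, $\theta = \omega$ and $\eta = (\varpi^*)_b$. Then $\eta^*(t) = \varpi(t/b)$. Proposition \ref{p:SecondOrder} applies with $K(r) = b^{-r}/(r-1)$, since $K(p) = A(p)$ by \eqref{eq:RegVarThreshold}. With $x = p - 1 \in (0,1)$, we have $b^p = \sin(\pi x/2)/x > 1$. Hence
\[ \frac{K'(p)}{K(p)} = -\log b - \frac1x < -\frac\pi2 \cot\frac{\pi x}{2} = \frac{A'(p)}{A(p)} , \]
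and the claim follows.

\emph{Case $p > 2$.} Take $a = \Phi$ and $b = 1$. We exchange the weights, so that $\theta = \varpi^*$ and $\eta = \omega_a$. Put $\xi = \varpi'(t) = (\varpi(t) + \omega(t))/t$, which is regularly varying of index $p - 1$. Then $\theta(\xi) = \omega(t)$ and $\theta'(\xi) = t$. By \eqref{eq:Varpi}, the weight $\theta$ has local index
\[ r_*(\xi) = 1 + \frac{\varpi(t)}{\omega(t)} = q + \varepsilon_*(\xi) , \qquad q = \frac{p}{p-1} , \qquad \varepsilon_*(\xi) \sim -\frac{\varepsilon(t)}{(p-1)^2} . \]
At $y = \omega'(t) = [r(t) - 1 + o(\varepsilon)]\,\xi$, we have
\[ \eta^*(ay) = \omega^*(y) = (r(t) - 1)\theta(\xi) . \]
We express $\theta(\xi)$ through $\theta(ay)$ by Lemma \ref{l:LocalPower}, and use $r(t) - 1 = 1/(r_* - 1) + o(\varepsilon)$. This shows that Proposition \ref{p:SecondOrder} applies at the index $q$ with $K(r) = a^{-r}(r-1)^{r-1}$. Again $K(q) = A(q)$ by \eqref{eq:RegVarThreshold}. With $x = q - 1 \in (0,1)$,
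\[ \frac{K'(q)}{K(q)} = 1 + \frac1q \log\frac{x}{\sin(\pi x/2)} \geq 1 + \log\frac2\pi > 0 > \frac{A'(q)}{A(q)} . \]
As $\varepsilon_*$ and $\varepsilon$ have opposite signs, the claim follows.

\emph{Case $p = 2$.} Here $\Phi = 1$, and we take $a = b = 1$. Suppose that $\varepsilon > 0$. Then $\omega - \varpi \sim \varepsilon\omega$ by \eqref{eq:Varpi}, so $\varpi^* \geq \omega^* - C$. The Beurling--H\"ormander theorem \cite{HorB} excludes (II). In case (III), both $\omega(t) \leq \alpha t^2/2 + O(\log t)$ and $\varpi^*(t) \leq t^2/(2\alpha) + O(\log t)$ would hold. This gives $\omega - \varpi \leq O(\log t)$, which is false. So we are in case (I).

Suppose that $\varepsilon < 0$. The function $L(t) = \omega(t)/t^2$ eventually decreases to a limit $L_\infty \geq 0$, and $-L'(t) = |\varepsilon(t)|\omega(t)/t^3$. Put
\[ v(z) = \int_{t_0}^\infty \log\Big| 1 - \frac{z^2}{t^2} \Big| \, |\varepsilon(t)| \, \omega(t) \frac{\mathrm{d}t}{t} - L_\infty \re z^2 . \]
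For $t > |z|$, split off the term $-\re(z^2)/t^2$ from the kernel. Together with the last term of $v$, it contributes $-L(|z|)\re z^2 = \omega(|z|)\cos 2\phi$. By regular variation and \eqref{eq:Kernel}, the remainder is $|\varepsilon|\,\omega(|z|)$ times
\[ \lim_{\rho \to 2^-} \Big[ \frac{\pi \cos\rho\phi}{\rho\sin(\pi\rho/2)} - \frac{\cos 2\phi}{2 - \rho} \Big] + o(1) = \frac12\cos 2\phi + \phi\sin 2\phi + o(1) . \]
Therefore $v(z) = \omega(|z|)\big[(1 + |\varepsilon|/2)\cos r\phi + o(\varepsilon)\big]$. This is \eqref{eq:Expansion} for $\theta = \omega$ and $K(r) = 1/(r-1)$, with $\Delta \sim |\varepsilon| > 0$. The existence part of the proof of Proposition \ref{p:SecondOrder} applies without change, and we are in case (II).
\end{proof}

\end{document}
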